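\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{$C^{1,\alpha}$ orthogonal coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth Riemannian metric, in every dimension, is diagonal in suitable coordinates of class $C^{1,\alpha}$, for any $\alpha<\frac18$. For $\alpha>\frac12$ the classical curvature obstruction persists. The construction is global and gives a triply orthogonal system on every closed orientable Riemannian $3$-manifold. We also show that $\frac12$ is the critical H\"older exponent of the coordinate frame in Dupin's theorem.
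\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the problem of diagonalizing a Riemannian metric. Given a smooth $n$-dimensional manifold $(M,g)$, one looks for \emph{orthogonal coordinates}, that is, coordinates in which
\begin{equation}\label{e:diag}
g=H_1^2\,dx_1^2+\dots+H_n^2\,dx_n^2 .
\end{equation}
This is a first order system of $\frac12n(n-1)$ equations for $n$ functions. In Euclidean space its study goes back to Dupin, Lam\'e and Darboux \cite{Dar}. The basic fact is Dupin's theorem: on each coordinate hypersurface, the coordinate lines are lines of curvature.

For $n=3$ the system is determined. Local solutions were classically known for analytic metrics \cite{Car}, and DeTurck and Yang \cite{DY} constructed them for smooth metrics by solving a hyperbolic system. For $n\ge4$ the system is overdetermined. The orthonormal frame $E_i=H_i^{-1}\partial_{x_i}$, which we call the \emph{frame of the coordinates}, must satisfy
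\begin{equation}\label{e:obs}
R(E_i,E_j,E_k,E_l)=0\qquad\text{for distinct }i,j,k,l,
\end{equation}
and most metrics have no smooth orthogonal coordinates; see \cite{DY,Tod}. Gauduchon and Moroianu \cite{GM} showed that there are none on $\mathbb{CP}^m$ or $\mathbb{HP}^m$ for $m\ge2$. In dimension four, Grant and Vickers \cite{GV} obtained a block diagonal form for analytic metrics as a substitute.

These results leave two questions. Equation \eqref{e:diag} makes sense for $C^1$ coordinates, so is there still an obstruction in that class? And can the local solutions in dimension three be replaced by global ones? We know of no earlier answer to either. For isometric immersions, the Nash--Kuiper theorem \cite{Nash,Kui} shows that curvature obstructions disappear in $C^1$, and also in $C^{1,\alpha}$ for small $\alpha$ \cite{CDS}. Those constructions oscillate in a normal direction, which a change of coordinates does not have.

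We show that \eqref{e:diag} is nevertheless flexible, both locally and globally, with H\"older exponents independent of $n$. We also find the exact exponent at which Dupin's theorem stops being true.

\subsection{Main results and ideas}
The global counterpart of a coordinate system is the following.

\begin{definition}
A \emph{total foliation} of $M$ is an $n$-tuple of smooth, transversely oriented, codimension one foliations whose conormals are everywhere linearly independent. A \emph{foliated chart} is a smooth chart $x$ in which the $i$-th foliation is given, with its orientation, by $dx_i$. A metric is \emph{diagonal} at a point if its matrix in foliated charts is diagonal there.
\end{definition}

\begin{theorem}\label{t:flex}{\bf [Diagonalization]}
Let $M$ be a closed manifold of dimension $n\ge2$ with a total foliation. Let $g$ be a smooth metric which is diagonal on a closed, possibly empty, set $K$. Suppose that
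\[
0<\beta<\tfrac12,\qquad 0<\alpha<\beta(1-2\beta).
\]
Then there is a $C^{1,\alpha}$ diffeomorphism $u$ of $M$, arbitrarily $C^0$-close to the identity, such that:
\begin{itemize}
\item[(i)] $u^*g$ is diagonal on $M$;
\item[(ii)] in foliated charts, the unit vectors $\partial_iu/|\partial_iu|$ are of class $C^\beta$;
\item[(iii)] $u=\mathrm{id}$ and $du=\Id$ on $K$.
\end{itemize}
\end{theorem}

The choice $\beta=\frac14$ allows every $\alpha<\frac18$. A metric given near a compact subset of $\R^n$ extends to a large torus, and $u^{-1}$ then provides orthogonal coordinates. Moreover, every closed orientable $3$-manifold has a total foliation, by a theorem of Hardorp \cite{Har} (see also \cite{ADN}). Thus both questions are answered.

\begin{corollary}
Let $\alpha<\frac18$. A smooth metric defined near the closure of a bounded open set $\Omega\subset\R^n$ has $C^{1,\alpha}$ orthogonal coordinates on all of $\Omega$. Every closed orientable smooth Riemannian $3$-manifold carries three mutually orthogonal codimension one foliations of class $C^{1,\alpha}$.
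\end{corollary}

For $n\ge3$, the bound $\frac12$ on $\beta$ in Theorem \ref{t:flex} cannot be raised. To see this, let $\Sigma\subset M$ be a smooth hypersurface with smooth orthogonal coordinates $y_1,\dots,y_{n-1}$ near $p\in\Sigma$. An \emph{orthogonal extension} is a $C^1$ system of orthogonal coordinates $x$ near $p$ in $M$ with $x=(y,0)$ on $\Sigma$.

\begin{theorem}\label{t:dupin}{\bf [Critical exponent in Dupin's theorem]}
Let $n\ge3$.
\begin{itemize}
\item[(a)] For every $\beta<\frac12$ there is an orthogonal extension whose frame is of class $C^\beta$.
\item[(b)] If there is an orthogonal extension whose frame is of class $C^\beta$ with $\beta>\frac12$, then the second fundamental form of $\Sigma$ is diagonal in the coordinates $y$ near $p$.
\end{itemize}
\end{theorem}

For instance, an orthogonal net of helices on a round cylinder in $\R^3$ extends for all $\beta<\frac12$ and for no $\beta>\frac12$. The closest earlier results are those of De Lellis--Inauen \cite{DI} and Cao--Inauen \cite{CI}, who found the same critical exponent for the boundary behaviour of isometric immersions in high codimension.

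Our last result limits the regularity of the coordinates themselves, even when $K$ is empty.

\begin{theorem}\label{t:rigid}{\bf [Curvature obstruction]}
The frame of any $C^{1,\alpha}$ orthogonal coordinates with $\alpha>\frac12$ satisfies \eqref{e:obs}. Consequently such coordinates exist nowhere on $\mathbb{CP}^m$ for $m\ge3$. If $n\ge6$, they do not exist near any point at which the curvature tensor is generic.
\end{theorem}

We do not determine the critical value of $\alpha$, which for $n\ge6$ lies in $[\frac18,\frac12]$. Nor do we treat the endpoint $\beta=\frac12$, or smooth global systems in dimension three.

Theorem \ref{t:flex} is proved by an iteration in the manner of \cite{Nash,CDS}. The building block compresses and dilates the leaves of one foliation at high frequency, by a relative amount $\mu$. The pattern drifts along the leaves, which tilts them by an angle $s\le\mu$, and the other foliations are bent so as to follow this tilt. Because tilt and compression are correlated, the angles between the foliations change by a prescribed amount of order $\mu s$, with an error of order $s^2$. All angles can be corrected at once, and this is why the exponents do not depend on $n$.

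Oscillating errors are removed by integrating them in the fast variable, as in \cite{CHI}. Near $K$ we tie the frequencies to a power of the local defect and work on a Whitney decomposition. This technique is taken from the work of Cao and Sz\'ekelyhidi \cite{CS} on isometric extensions; see also \cite{HW}.

\section{Preliminaries}

We begin with two mollification estimates. Write $w^\ell$ for the convolution of $w$ with a standard even kernel $\varphi_\ell$ of width $\ell\le1$, and $\|\cdot\|_m$ for the $C^m$ norm. The estimates are local.

\begin{lemma}\label{l:moll}
{\rm (i)} If $w\in C^\alpha$ and $F$ is smooth, then
\[
\|F(w^\ell)-F(w)^\ell\|_m\le C\ell^{2\alpha-m}.
\]
{\rm (ii)} If $f,w$ are smooth and $\beta>\frac12$, then
\[
\|(f\partial_pw)^\ell-f\partial_pw^\ell\|_0\le C\ell^{2\beta-1}[f]_\beta[w]_\beta .
\]
\end{lemma}

\begin{proof}
Part (i) is the commutator estimate of \cite{CET,CDS}. To prove it at a point $x$, subtract from $F$ its affine Taylor polynomial at $w(x)$. This does not change the difference, and afterwards each of the two terms satisfies the bound separately.

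For (ii), the difference at $x$ is $\int\psi\,\partial_pw$, where $\psi=(f-f(x))\varphi_\ell(x-\cdot)$. We have $[\psi]_\beta\le C\ell^{-n}[f]_\beta$. Young's inequality \cite{You} states that $|\int_I\psi\,dw|\le C|I|^{2\beta}[\psi]_\beta[w]_\beta$ on an interval $I$ at whose endpoint $\psi$ vanishes. Apply it on each line in the $p$-th direction and integrate over the lines.
\end{proof}

Now let $M$ be closed, with a total foliation. Choose a smooth frame $e_1,\dots,e_n$ such that $e_i$ is a positive multiple of $\partial_i$ in foliated charts. Distances and gradients refer to the metric in which this frame is orthonormal. The symbol $D^m$ stands for any product of $m$ of the derivations $e_i$. For positive functions $A$ and $\lambda$ we write
\[
f=O_\lambda(A)\qquad\text{if}\qquad |D^mf|\le CA\lambda^m\ \text{ pointwise},
\]
for all $m$ from $0$ up to a specified order.

A metric $g$ is described by the matrix $G_{ij}=g(e_i,e_j)$. For a map $\Phi$, define the matrix $P$ by $d\Phi(e_j)=\sum_iP_{ij}\,e_i\circ\Phi$, and let $G'$ be the matrix of $\Phi^*g$. Then
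\begin{equation}\label{e:chain}
G'=P^T(G\circ\Phi)P,\qquad e_j(f\circ\Phi)=\sum_iP_{ij}\,(e_if)\circ\Phi .
\end{equation}

Our parameters will depend on the point, in the following controlled way.

\begin{definition}\label{d:cells}
Let $U\subset M$ be open. Positive functions $\lambda,\mu,s$ on $U$ are \emph{moderate} if every ball $B(y,1/\lambda(y))$, $y\in U$, lies in $U$ and each function varies on it by a factor of at most $2$.

Given $\gamma\ge2$ and $N\ge0$, a \emph{system of cells} is a locally finite family of foliated charts $(U_a,x^a)$ in $U$, with functions $\chi_a\in C_c^\infty(U_a)$ satisfying $\sum_a\chi_a^2=1$, such that:
\begin{itemize}
\item[(a)] the cells $U_a$ are coloured with at most $\gamma$ colours, and distinct cells of one colour are disjoint;
\item[(b)] each of $\lambda,\mu,s$ varies on $U_a$ by a factor of at most $2$;
\item[(c)] on $\operatorname{supp}\chi_a$ we have $e_ix_i^a\ge\gamma^{-1}$, and $|D^m(e_ix^a_i)|$ and $|D^m\chi_a|$ are at most $\gamma\lambda^m$ for $0\le m\le N+2$.
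\end{itemize}
\end{definition}

\section{Main Iteration Propositions}

The first proposition reduces the off-diagonal entries from size $\mu s$ to size $s^2$.

\begin{proposition}\label{p:step}{\bf [Step]}
There are constants $\mu_0>0$ and $C$, depending only on $n,\gamma,N$, and a constant $\lambda_*\ge1$, depending also on the frame, with the following property. Let $\lambda,\mu,s$ be moderate functions on $U$, with a system of cells, such that
\[
s\le\mu\le\mu_0,\qquad \lambda s\ge\lambda_*.
\]
Let $g$ be a smooth metric on $U$ such that, for $i\ne j$ and $0\le m\le N+2$,
\begin{equation}\label{e:hyp}
G_{ii}\ge\gamma^{-1},\qquad |D^mG_{ii}|\le\gamma\lambda^m,\qquad |D^mG_{ij}|\le\gamma\mu s\lambda^m .
\end{equation}
Put $\Lambda=\lambda/s$. Then there is a local diffeomorphism $\Phi:U\to U$ such that, for $i\ne j$ and up to order $N$,
\begin{gather}
\dist(\Phi(y),y)\le C\mu/\Lambda,\qquad P_{ii}=1+O_\Lambda(\mu),\qquad P_{ij}=O_\Lambda(s),\label{e:P}\\
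G'_{ii}=G_{ii}+O_\Lambda(\mu),\qquad G'_{ij}=O_\Lambda(s^2).\label{e:G}
\end{gather}
Moreover, $\Phi$ is the identity outside the supports of those $\chi_a$ for which $g$ is not diagonal on all of $U_a$.
\end{proposition}

\begin{proof}
Unless stated otherwise, constants in this proof depend only on $n,\gamma,N$. Write $h_i=G_{ii}$ and $\nu=\lambda/\mu$, so that
\begin{equation}\label{e:par}
\lambda\le\nu\le\Lambda,\qquad \frac{\lambda}{\Lambda}=\frac{\mu\nu}{\Lambda}=s .
\end{equation}
A subscript $a$ on a parameter denotes its value at a fixed point of $U_a$. By a \emph{wave} with amplitude $B$ and phase $\phi$ we mean a function $B\sin(\phi+c)$, where $c$ is a constant.

\smallskip
\emph{The leading perturbation.} Fix $j$. Let $\omega=(a,i,\pm)$ run over both signs, all $i\ne j$, and all cells on which $g$ is not everywhere diagonal. Set $m_\omega=(32\gamma^2)^r$, where $r\ge1$ numbers the triples (colour of $a$, $i$, sign). Define
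\begin{align*}
\phi_\omega&=m_\omega\Lambda_ax^a_j\pm\nu_ax^a_i,\\
A_\omega&=\chi_a\left[\frac{\Lambda_a}{m_\omega\nu_a\,(e_jx_j^a)(e_ix_i^a)}\Big(4\gamma^2\mu_as_a\mp\frac{G_{ij}}{2h_j}\Big)\right]^{1/2},\\
f_j&=\sum_\omega\Lambda_a^{-1}A_\omega\sin\phi_\omega .
\end{align*}
On $U_a$ we have $|G_{ij}|/(2h_j)\le2\gamma^2\mu_as_a$. Hence the square bracket is comparable to $\mu^2$, and $A_\omega=O_\lambda(\mu)$ up to order $N+2$. At each point only a bounded number of terms is nonzero.

On $\operatorname{supp}\chi_a$, the ratio $e_j\phi_\omega/(m_\omega\Lambda)$ lies between $(4\gamma)^{-1}$ and $4\gamma$. Distinct indices $\omega,\omega'$ with overlapping supports have $m_\omega\ne m_{\omega'}$. Therefore each phase
\begin{equation}\label{e:phases}
\phi\in\{\phi_\omega,\ 2\phi_\omega,\ \phi_\omega\pm\phi_{\omega'}\},\qquad\omega\ne\omega',
\end{equation}
satisfies, on the common support of the amplitudes involved,
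\begin{equation}\label{e:nonres}
|e_j\phi|\ge\Lambda,\qquad e_j\phi=O_\lambda(\Lambda),\qquad e_k\phi=O_\lambda(\nu)\quad(k\ne j).
\end{equation}

Put $z_j=1+e_jf_j$ and $a_{ji}=e_if_j$ for $i\neq j$. We have
\begin{equation}\label{e:df}
e_kf_j=\sum_\omega\Lambda_a^{-1}\big(A_\omega\,e_k\phi_\omega\cos\phi_\omega+e_kA_\omega\sin\phi_\omega\big).
\end{equation}
Thus $z_j-1$ and $a_{ji}$ are sums of waves with amplitudes $O_\lambda(\mu)$ and $O_\lambda(s)$ respectively. In particular,
\begin{equation}\label{e:f}
\begin{gathered}
f_j=O_\Lambda(\mu/\Lambda),\qquad z_j=1+O_\Lambda(\mu),\qquad a_{ji}=O_\Lambda(s),\\
e_ka_{ji}=O_\Lambda(s\nu)\quad(k\ne j).
\end{gathered}
\end{equation}

\smallskip
\emph{The corrector.} For $i\ne j$, consider
\[
Q_{ij}=\frac{z_j}{h_i}\Big(h_ja_{ji}+\tfrac12G_{ij}\Big).
\]
Expand $(z_j-1)a_{ji}$ by means of \eqref{e:df}. Its non-oscillating part is
\[
\sum_\omega\frac{A_\omega^2\,e_j\phi_\omega\,e_i\phi_\omega+e_jA_\omega\,e_iA_\omega}{2\Lambda_a^2}
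=-\frac{G_{ij}}{2h_j}+O_\lambda(\mu^2s^2).
\]
Indeed, only the indices $(a,i,\pm)$ contribute to the first term, and each such pair contributes $-\chi_a^2G_{ij}/(2h_j)$. This cancels the non-oscillating term $\frac12G_{ij}$ in $Q_{ij}$. Up to an error $O_\Lambda(s^2)$, the function $Q_{ij}$ is therefore a sum of waves $B\sin(\phi+c)$ of two types:
\begin{itemize}
\item[(I)] $B=O_\lambda(s)$ and $\phi=\phi_{(a,i,\pm)}$, so that $e_k\phi=0$ for $k\ne i,j$;
\item[(II)] $B=O_\lambda(\mu s)$ and $\phi$ is one of the phases \eqref{e:phases}.
\end{itemize}
These amplitudes are controlled up to order $N+1$. Summing over the same waves, define
\[
q_{ij}=\sum\frac{B}{e_j\phi}\cos(\phi+c)=O_\Lambda(s/\Lambda).
\]
A derivative falling on an amplitude $B/e_j\phi$ produces $O_\Lambda(s\lambda/\Lambda)=O_\Lambda(s^2)$. For $k\neq i,j$, the derivative $e_k$ falling on a phase produces zero in type (I), and $O_\Lambda(\mu s\nu/\Lambda)=O_\Lambda(s^2)$ in type (II). Hence
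\begin{equation}\label{e:q}
e_jq_{ij}=-Q_{ij}+O_\Lambda(s^2),\qquad e_kq_{ij}=O_\Lambda(s^2)\quad(k\ne i,j).
\end{equation}

Now set
\[
v_i=f_i+\sum_{j\ne i}\big(a_{ij}f_j+q_{ij}\big).
\]
Then $v_i=O_\Lambda(\mu/\Lambda)$ up to order $N+1$, and $1+e_iv_i=z_i+O_\Lambda(s)$. Let $k\ne i$. By \eqref{e:par} and \eqref{e:f}, we have $(e_ka_{ij})f_j=O_\Lambda(s^2)$. The term $a_{ij}e_kf_j$ equals $a_{ik}(z_k-1)$ if $j=k$, and is $O_\Lambda(s^2)$ otherwise. Together with \eqref{e:q}, this gives
\begin{equation}\label{e:dv}
e_kv_i=z_k\Omega_{ik}+O_\Lambda(s^2),\qquad h_i\Omega_{ik}:=h_ia_{ik}-h_ka_{ki}-\tfrac12G_{ik}.
\end{equation}
Note that $\Omega_{ik}=O_\Lambda(s)$ and
\begin{equation}\label{e:cancel}
h_i\Omega_{ik}+h_k\Omega_{ki}+G_{ik}=0 .
\end{equation}

\smallskip
\emph{The map.} For $\xi\in\R^n$, let $\mathcal E(\cdot,\xi)$ be the time one flow of $\sum_i\xi_ie_i$. Put $\Phi_t(y)=\mathcal E(y,tv(y))$ for $0\le t\le1$, and $\Phi=\Phi_1$. If $\mu_0$ is small, then $\Phi_t(y)\in B(y,1/\lambda(y))$. The matrix of $d\Phi_t$ has the form
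\[
\mathcal A(y,tv)+t\,\mathcal B(y,tv)\,(e_kv_i)_{ik},
\]
where $\mathcal A,\mathcal B$ are smooth, depend only on the frame, and equal $\Id$ at $\xi=0$. Replacing them by $\Id$ causes an error $O_\Lambda(C_*\mu/\Lambda)$, with $C_*$ depending on the frame. Since $\mu/\Lambda\le s^2/\lambda_*$, this error is $O_\Lambda(s^2)$ once $\lambda_*\ge C_*$. Thus
\begin{equation}\label{e:Pexp}
P_{ii}=z_i+O_\Lambda(s),\qquad P_{ik}=z_k\Omega_{ik}+O_\Lambda(s^2)\quad(i\ne k).
\end{equation}
This proves \eqref{e:P}, and $P$ is invertible if $\mu_0$ is small. The claim about the support follows from the construction.

Finally, apply the identity
\[
G\circ\Phi-G=\sum_kv_k\int_0^1(e_kG)\circ\Phi_t\,dt
\]
together with the chain rule \eqref{e:chain}. As the parameters are moderate, we obtain
\[
h_i\circ\Phi=h_i+O_\Lambda(\mu s),\qquad G_{ik}\circ\Phi=G_{ik}+O_\Lambda(\mu^2s^2)\quad(i\ne k).
\]
Insert this and \eqref{e:Pexp} in \eqref{e:chain}. The diagonal estimate in \eqref{e:G} follows. For $i\ne k$ we get
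\[
G'_{ik}=z_iz_k\big(h_i\Omega_{ik}+h_k\Omega_{ki}+G_{ik}\big)+O_\Lambda(s^2),
\]
and the bracket vanishes by \eqref{e:cancel}.
\end{proof}

Proposition \ref{p:step} loses two derivatives. We now turn it into a statement that can be iterated. Fix the frame, a closed set $K$ with complement $U$, and numbers
\[
1<b<2,\qquad 0<\eta<1-\tfrac b2,\qquad N\ge\tfrac2\eta,\qquad \kappa=\frac{b/2+2\eta}{b-1}>1,
\]
with $N$ an integer. To a constant $L$ and a locally Lipschitz function $\delta:U\to(0,1)$ we associate
\begin{equation}\label{e:weights}
\lambda=L\delta^{-\kappa},\qquad \mu=\delta^{1-b/2-\eta},\qquad s=\delta^{b/2+\eta}.
\end{equation}
Thus $s\le\mu$ and $\mu s=\delta$. We call a smooth metric on $U$ \emph{$\delta$-adapted} if
\begin{equation}\label{e:adapted}
\begin{gathered}
|\nabla\log\delta|\le\lambda,\qquad \lambda\dist(\cdot,K)\ge1,\\
|D^mG_{ii}|\le\lambda^m\ \ (1\le m\le N),\qquad |D^mG_{ij}|\le\delta\lambda^m\ \ (i\ne j,\ 0\le m\le N).
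\end{gathered}
\end{equation}
The distance to the empty set is taken to be infinite.

\begin{proposition}\label{p:stage}{\bf [Stage]}
For every $\Gamma\ge1$ there are positive constants $\delta_*,L_*,C$ with the following property. Suppose that $\delta\le\delta_*$ and $L\ge L_*$, and that $g$ is $\delta$-adapted with $\Gamma^{-1}\le G_{ii}\le\Gamma$. Then there is a local diffeomorphism $\Phi:U\to U$ such that $\Phi^*g$ is $\delta^b$-adapted, $|G'_{ii}-G_{ii}|\le C\mu$, and \eqref{e:P} holds with $\Lambda=L\delta^{-b\kappa}$.
\end{proposition}

\begin{proof}
Put $\tilde\lambda=\lambda\delta^{-\eta}$, so that $\Lambda=\tilde\lambda/s$. By \eqref{e:adapted} we have $|\nabla\lambda^{-1}|\le\kappa$. So for small $\delta_*$, the ball $B(y,10/\tilde\lambda(y))$ lies in $U$ and $\lambda\le2\lambda(y)$ on it. The oscillation of $\log\delta$ on this ball is then at most $40\delta_*^\eta$. Hence $\lambda,\tilde\lambda,\mu,s$ vary there by a factor of at most $2$, if $\delta_*$ is small.

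Choose a maximal family of disjoint balls $B(y_a,1/(10\tilde\lambda(y_a)))$, and set $U_a=B(y_a,1/\tilde\lambda(y_a))$. The concentric balls of half the radius of $U_a$ cover $U$. By comparison of volumes, each $U_a$ meets a bounded number of the others, so a bounded number of colours suffices. For large $L_*$, each $U_a$ lies in one of finitely many fixed foliated charts. With standard cutoffs we obtain a system of cells for $\tilde\lambda,\mu,s$, whose constant $\gamma$ is independent of $\delta$ and $L$.

Let $T_a$ be the Taylor polynomial of degree $N-1$ of the matrix $G$ at $y_a$, in the chart $x^a$. Put $\tilde G=\sum_a\chi_a^2T_a$. Taylor's theorem gives
\begin{equation}\label{e:taylor}
|D^m(G-\tilde G)|\le C(\lambda/\tilde\lambda)^N\tilde\lambda^m\le C\delta^2\tilde\lambda^m,\qquad 0\le m\le N .
\end{equation}
Up to order $N+2$, the diagonal entries of $\tilde G$ are $O_{\tilde\lambda}(1)$ and the others are $O_{\tilde\lambda}(\delta)$. So $\tilde G$ is a metric satisfying \eqref{e:hyp} with $\tilde\lambda$ in place of $\lambda$, after enlarging $\gamma$ in terms of $\Gamma$. Also $\tilde\lambda s\ge\lambda\delta\ge L$, so we may take $L_*\ge\lambda_*$.

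Apply Proposition \ref{p:step} to $\tilde G$. By \eqref{e:chain} and \eqref{e:taylor},
\[
P^T\big((G-\tilde G)\circ\Phi\big)P=O_\Lambda(s^2).
\]
Consequently the matrix of $\Phi^*g$ satisfies $G'_{ii}=\tilde G_{ii}+O_\Lambda(\mu)$ and $G'_{ij}=O_\Lambda(s^2)$. For small $\delta_*$ it follows that
\begin{align*}
|D^mG'_{ii}|&\le C(s+\mu)\Lambda^m\le\Lambda^m&&(1\le m\le N),\\
|D^mG'_{ij}|&\le C\delta^{b+2\eta}\Lambda^m\le\delta^b\Lambda^m&&(0\le m\le N).
\end{align*}
The first line of \eqref{e:adapted} holds for $\delta^b$ because $\Lambda\ge2\lambda$.
\end{proof}

To start the iteration we need a smallness condition that does not involve $\Gamma$. Define
\[
\sigma(g)=\max_{i\ne j}\,\sup_M\frac{|G_{ij}|}{(G_{ii}G_{jj})^{1/2}} .
\]
This number does not depend on the choice of the frame.

\begin{corollary}\label{c:uniform}
There are $\sigma_0\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $g$ be a smooth metric on $M$, diagonal near $K$, with $\sigma(g)\le\sigma$ for some $\sigma\in(0,\sigma_0]$. Then there is a local diffeomorphism $\Phi$ of $M$, equal to the identity near $K$ and arbitrarily $C^0$-close to the identity, such that
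\[
\sigma(\Phi^*g)\le\sigma/4,\qquad |\log(G'_{ii}/G_{ii})|\le C\sigma^{1/3}.
\]
\end{corollary}

\begin{proof}
Normalize the frame so that $G_{ii}=1$. As cells, take the open stars of the vertices in the barycentric subdivision of a fine triangulation. They can be coloured with $n+1$ colours. If the triangulation is fine enough, then $g$ is diagonal on all cells that meet $K$, and each cell has a foliated chart with $\frac12\le e_ix_i^a\le2$.

Apply Proposition \ref{p:step} with $U=M$, $\gamma=n+1$, $N=0$, $\mu=\sigma^{1/3}$ and $s=\sigma^{2/3}$. Its hypotheses hold for every sufficiently large constant $\lambda$. We obtain $\sigma(\Phi^*g)\le C\sigma^{4/3}$ and $|G'_{ii}-1|\le C\sigma^{1/3}$, with $C=C(n)$. The displacement tends to zero as $\lambda\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{t:flex}}

We first make the off-diagonal entries small, and then iterate Proposition \ref{p:stage}.

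\smallskip
{\bf Step 1. Choice of exponents.} Choose $\theta\in(\beta,\frac12)$ with $\alpha<\theta(1-2\theta)$, and put $b=1/(1-\theta)$. At $\eta=0$ we would have
\[
\frac{b/2}{b\kappa}=\theta,\qquad\frac{1-b/2}{b\kappa}=\theta(1-2\theta).
\]
We can therefore fix a small $\eta>0$, and then $N$, so that
\begin{equation}\label{e:exp}
\alpha b\kappa<1-\tfrac b2-\eta,\qquad \beta b\kappa<\tfrac b2+\eta .
\end{equation}

\smallskip
{\bf Step 2. Initial approximation.} We claim that there is a constant $\Gamma$ with the following property. For every $\bar\delta>0$ there is a smooth local diffeomorphism $u_0$, equal to the identity near $K$ and arbitrarily $C^0$-close to the identity, such that the matrix $G^0$ of $u_0^*g$ satisfies
\begin{equation}\label{e:init}
\Gamma^{-1}\le G^0_{ii}\le\Gamma,\qquad |G^0_{ij}|\le\bar\delta\quad(i\ne j).
\end{equation}

If two metrics satisfy $|g''-g'|\le\tau g'$ as quadratic forms, with $\tau<1$, then so do their pullbacks by any map. In this situation
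\begin{equation}\label{e:switch}
\sigma(g'')\le\frac{\sigma(g')+\tau}{1-\tau}.
\end{equation}
Let $g_0$ be the diagonal part of $g$. For a smooth function $\zeta:M\to[0,1]$ vanishing near $K$, put $g_t=g_0+t\zeta(g-g_0)$. Since $g=g_0$ on $K$, we can choose $\zeta$ so that $g_1$ is as close to $g$ in $C^0$ as we wish. There is an integer $R$, independent of $\zeta$, such that
\[
|g_{t+1/R}-g_t|\le\tfrac14\sigma_0\,g_t\qquad\text{for }0\le t\le1-1/R.
\]

Suppose that $\sigma(w^*g_t)\le\sigma_0/4$, which is true for $t=0$ and $w=\mathrm{id}$. By \eqref{e:switch}, $\sigma(w^*g_{t+1/R})\le\sigma_0$. Corollary \ref{c:uniform} restores the bound $\sigma_0/4$ after replacing $w$ by $w\circ\Phi$. After $R$ such moves we reach $t=1$.

We then apply the corollary with $\sigma=4^{-r}\sigma_0$, for $r=1,2,\dots$, until $\sigma(w^*g_1)$ is as small as required. As $R$ is fixed and $\sum_r4^{-r/3}<\infty$, the diagonal entries stay between positive bounds that are independent of $\zeta$ and of the number of applications. One more use of \eqref{e:switch}, passing from $g_1$ to $g$, proves the claim with $u_0=w$.

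\smallskip
{\bf Step 3. Inductive construction.} Take the constants of Proposition \ref{p:stage} for $2\Gamma$. Choose $\bar\delta\le\delta_*$ small, and let $u_0$ be as in Step 2. Let $C_1\ge1$ be a Lipschitz constant for the entries of $G^0$. On $U=M\setminus K$, define
\[
\delta_0=\min\{\bar\delta,\ C_1\dist(\cdot,K)\},\qquad\delta_q=\delta_0^{\,b^q}.
\]
Let $\lambda_q,\mu_q,s_q$ be associated with $\delta_q$ by \eqref{e:weights}. We have $|G^0_{ij}|\le\delta_0$ for $i\neq j$. Since $\kappa>1$, we also have $\delta_0\lambda_0\ge L$. It follows that $u_0^*g$ is $\delta_0$-adapted for all large $L$.

Proposition \ref{p:stage} now gives maps $\Phi_q$ and $u_{q+1}=u_q\circ\Phi_q$ on $U$ such that $u_q^*g$ is $\delta_q$-adapted for every $q$. The diagonal entries change in total by at most $C\sum_q\sup\mu_q$. For small $\bar\delta$ they therefore stay in $[(2\Gamma)^{-1},2\Gamma]$, and the induction continues indefinitely. We extend each $u_q$ by the identity on $K$.

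\smallskip
{\bf Step 4. Convergence.} Embed $M$ smoothly in a Euclidean space, and set
\[
X_j^q=e_ju_q,\qquad Y_j^q=X_j^q/|X_j^q|.
\]
The lengths $|X_j^q|$ are bounded above and below, uniformly in $q$. By \eqref{e:chain},
\begin{equation}\label{e:X}
X_j^{q+1}=P_{jj}\Big(X_j^q\circ\Phi_q+\sum_{i\ne j}\frac{P_{ij}}{P_{jj}}\,X_i^q\circ\Phi_q\Big).
\end{equation}

We claim that $|DX^q|\le\lambda_q$ on $U$. This holds for $q=0$ if $L$ is large. If it holds for $q$, then \eqref{e:P} and the inequality $\lambda_q\le s_q\lambda_{q+1}$ give
\[
|DX^{q+1}|\le C\mu_q\lambda_{q+1}\le\lambda_{q+1},
\]
provided $\bar\delta$ was chosen small. This proves the claim. In particular, $|X^q\circ\Phi_q-X^q|\le Cs_q$. The factor $P_{jj}$ in \eqref{e:X} disappears on normalization, so on $U$ we obtain, for $m=0,1$,
\begin{equation}\label{e:incr}
|D^m(X^{q+1}-X^q)|\le C\mu_q\lambda_{q+1}^m,\qquad |D^m(Y^{q+1}-Y^q)|\le Cs_q\lambda_{q+1}^m .
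\end{equation}
Furthermore,
\[
|u_{q+1}-u_q|\le C\mu_q/\lambda_{q+1}\le C\mu_q\dist(\cdot,K),
\]
and $\mu_q$ tends to zero at $K$. Hence each $u_q$ is $C^1$ on $M$, with $du_q=\Id$ on $K$.

Put $Z=X^{q+1}-X^q$ and $S_q=\sup\mu_q\lambda_{q+1}^\alpha$. Let $y,z$ be points at distance $d$. If $y\in U$ and $d<1/\lambda_{q+1}(y)$, the case $m=1$ of \eqref{e:incr} gives $|Z(y)-Z(z)|\le CS_qd^\alpha$. The same applies with $y$ and $z$ exchanged. In all remaining cases, the estimate with $m=0$ bounds both $|Z(y)|$ and $|Z(z)|$ by $CS_qd^\alpha$. Arguing in the same way for $Y$, we find
\begin{align*}
\|X^{q+1}-X^q\|_{C^\alpha}&\le CL^\alpha\sup\delta_q^{\,1-b/2-\eta-\alpha b\kappa},\\
\|Y^{q+1}-Y^q\|_{C^\beta}&\le CL^\beta\sup\delta_q^{\,b/2+\eta-\beta b\kappa}.
\end{align*}
Both bounds are summable in $q$, by \eqref{e:exp}. So $u_q$ converges in $C^{1,\alpha}$ to a map $u$ satisfying (ii) and (iii), with $\|u-u_0\|_0\le C/L$.

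Since $\delta_q\to0$, the vectors $e_ju$ are $g$-orthogonal, which is (i). They are also nonzero. Thus $u$ is a local diffeomorphism of a closed manifold, and hence a covering map. Being close to the identity, it is homotopic to the identity, so the covering has one sheet. This completes the proof. \qed

\section{Proof of Theorem \ref{t:dupin}}

{\bf Step 1. Existence.} In Fermi coordinates $(y,t)$ along $\Sigma$, the metric is diagonal on $\{t=0\}$. Using a cutoff function, interpolate between $g$ near $p$ and the Euclidean metric of these coordinates away from $p$. The result is a metric on a torus which is diagonal on $K=\{t=0\}$. Let $u$ be given by Theorem \ref{t:flex}. The components of $u^{-1}$ form an orthogonal extension whose frame is of class $C^\beta$. This proves (a).

\smallskip
{\bf Step 2. Two approximate symmetries.} Now let $\frac12<\beta<1$, and work in a smooth chart near $p$. Put $\rho_j=|dx_j|$ and $\vartheta_j=dx_j/\rho_j$. The forms $\vartheta_j$ are dual to the frame $E_j$ and are of class $C^\beta$. Define
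\[
c_{ijk}=(\nabla_{E_i}\vartheta_j^\ell)(E_k).
\]
By Lemma \ref{l:moll}(i), the gradient of $\langle\vartheta_j^\ell,\vartheta_k^\ell\rangle$ is $O(\ell^{2\beta-1})$. Since $\vartheta^\ell-\vartheta=O(\ell^\beta)$ and $\nabla\vartheta^\ell=O(\ell^{\beta-1})$, we deduce
\begin{equation}\label{e:anti}
c_{ijk}+c_{ikj}=O(\ell^{2\beta-1}).
\end{equation}

Next let $i,j,k$ be distinct. For $r>0$, consider the smooth form
\[
\psi_r=\frac{d(x_j^r)}{\rho_j^r}=\frac{(\rho_j\vartheta_j)^r}{\rho_j^r},
\]
where the superscript again denotes mollification. This is a weighted average of $\vartheta_j$, and the weight $\rho_j$ is bounded above and below. Therefore $|\psi_r-\vartheta_j|\le Cr^\beta$ and $|\nabla\psi_r|\le Cr^{\beta-1}$, so the forms $\psi_r$ are bounded in $C^\beta$.

Let $V_r,W_r$ be the orthogonal projections of $E_i^r,E_k^r$ onto $\ker\psi_r$. They are bounded in $C^\beta$ and converge uniformly to $E_i,E_k$. As $\psi_r$ is a multiple of an exact form, $d\psi_r(V_r,W_r)=0$. Lemma \ref{l:moll}(ii) then gives
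\[
|d(\psi_r^\ell)(V_r,W_r)|\le C\ell^{2\beta-1},
\]
uniformly in $r$. Letting $r\to0$ with $\ell$ fixed, we obtain
\begin{equation}\label{e:sym}
c_{ijk}-c_{kji}=d\vartheta_j^\ell(E_i,E_k)=O(\ell^{2\beta-1}).
\end{equation}

\smallskip
{\bf Step 3. Restriction to $\Sigma$.} Use \eqref{e:sym} and \eqref{e:anti} alternately. For distinct indices, and up to errors $O(\ell^{2\beta-1})$,
\[
c_{ijk}=c_{kji}=-c_{kij}=-c_{jik}=c_{jki}=c_{ikj}=-c_{ijk}.
\]
Hence $c_{ijk}\to0$ uniformly as $\ell\to0$.

Take $j=n$ and distinct $i,k<n$. Along $\Sigma$, the form $\vartheta_n$ is the unit conormal, and $E_i,E_k$ are the smooth unit tangents to the $y_i$- and $y_k$-lines. So the restriction of $c_{ink}$ to $\Sigma$ converges, as a distribution on $\Sigma$, to $(\nabla_{E_i}\vartheta_n)(E_k)$. Up to sign, this is the second fundamental form evaluated on $E_i,E_k$. It therefore vanishes, which proves (b). \qed

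\section{Proof of Theorem \ref{t:rigid}}

As in \cite{CDS}, we mollify the parametrization. This produces cubic error terms of size $\ell^{3\alpha-2}$, which are too large when $\alpha\le\frac23$. They cancel after integration against a suitable weight.

\smallskip
{\bf Step 1. The mollified metric.} Let $u$ be the inverse of the coordinate map, written in a smooth chart of $M$, and assume $\frac12<\alpha<1$. Let $G$ be the matrix of $(u^\ell)^*g$ in the coordinates $x$, and put $\varepsilon=\ell^\alpha$ and $p_a=\frac12\log G_{aa}$. Lemma \ref{l:moll}(i), applied to $w=(u,du)$, gives
\begin{equation}\label{e:Gest}
\partial^mG=O(\varepsilon\ell^{-m})\ \ (m\ge1),\qquad \partial^mG_{ab}=O(\varepsilon^2\ell^{-m})\ \ (a\ne b,\ m\ge0).
\end{equation}
The curvature components of $G$ are $R_{ijkl}=R(\partial_iu^\ell,\partial_ju^\ell,\partial_ku^\ell,\partial_lu^\ell)$, and they converge uniformly as $\ell\to0$. They are given by the classical formula
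\begin{gather*}
R_{ijkl}=S_{il,jk}-S_{ik,jl},\\
S_{il,jk}=\tfrac12(\partial_j\partial_kG_{il}+\partial_i\partial_lG_{jk})+\sum_{a,b}G^{ab}\Gamma_{a,jk}\Gamma_{b,il},
\end{gather*}
where $\Gamma_{a,jk}=\frac12(\partial_jG_{ak}+\partial_kG_{aj}-\partial_aG_{jk})$.

For distinct $a,b,c$, the only second derivative of a diagonal entry occurring in $R_{abca}$ is $\partial_b\partial_cG_{aa}$. Since $R_{abca}$ is bounded, \eqref{e:Gest} yields
\begin{equation}\label{e:lame}
\partial_b\partial_cp_a=O(\varepsilon^2\ell^{-2})\qquad\text{for distinct }a,b,c .
\end{equation}

\smallskip
{\bf Step 2. Cancellation.} Fix distinct $i,j,k,l$ and a test function $\chi$, and put
\[
W=\exp(-p_i-p_j-p_k-p_l).
\]
Write $f\equiv f'$ if $\int\chi W(f-f')\,dx\to0$ as $\ell\to0$. Terms of size $\varepsilon^4\ell^{-2}=\ell^{4\alpha-2}$ are negligible in this sense.

We have $G^{ab}=\delta_{ab}G_{aa}^{-1}+O(\varepsilon^2)$ and $\Gamma_{j,jk}=G_{jj}\partial_kp_j$. A symbol $\Gamma_{a,bc}$ with distinct indices is $O(\varepsilon^2\ell^{-1})$. Hence $S_{il,jk}\equiv T_{il,jk}+T_{jk,il}$, where
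\[
T_{il,jk}=\tfrac12\partial_j\partial_kG_{il}+\partial_kp_j\,\Gamma_{j,il}+\partial_jp_k\,\Gamma_{k,il}.
\]
By \eqref{e:lame},
\[
\partial_j\partial_k(\chi W)=-\chi W\,\partial_j\partial_k(p_j+p_k)+O(\varepsilon^2\ell^{-2}).
\]
Two integrations by parts therefore give
\begin{equation}\label{e:first}
\tfrac12\partial_j\partial_kG_{il}\equiv-\tfrac12G_{il}\,\partial_j\partial_k(p_j+p_k).
\end{equation}
In the second term of $T_{il,jk}$ we integrate by parts once. Using $\partial(\chi W)=O(\varepsilon\ell^{-1})$ and then \eqref{e:lame}, we get
\begin{align*}
\partial_kp_j\,\Gamma_{j,il}&\equiv\tfrac12\big(G_{il}\,\partial_j\partial_kp_j-G_{jl}\,\partial_i\partial_kp_j-G_{ij}\,\partial_l\partial_kp_j\big)\\
&\equiv\tfrac12G_{il}\,\partial_j\partial_kp_j .
\end{align*}
Likewise $\partial_jp_k\,\Gamma_{k,il}\equiv\frac12G_{il}\,\partial_j\partial_kp_k$. These two terms cancel \eqref{e:first}, so $T_{il,jk}\equiv0$.

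The weight $W$ is symmetric in the four indices, so the same holds for every permutation of them. Thus $R_{ijkl}\equiv0$. Since $WR_{ijkl}$ converges uniformly to $R(E_i,E_j,E_k,E_l)$ and $\chi$ is arbitrary, \eqref{e:obs} follows.

\smallskip
{\bf Step 3. Non-existence.} What remains is algebra, as in the smooth case \cite{DY,GM}. In a fixed frame, \eqref{e:obs} imposes $2\binom n4$ independent linear conditions on the curvature tensor. For $n\ge6$ this number exceeds $\dim O(n)=\binom n2$. The tensors satisfying \eqref{e:obs} in some orthonormal frame therefore form a closed null set.

On $\mathbb{CP}^m$, let $J_{ij}$ be the skew orthogonal matrix of the complex structure in the frame $E$. For distinct indices, \eqref{e:obs} reads $2J_{ij}J_{kl}=J_{ik}J_{lj}+J_{il}J_{jk}$. Permuting $j,k,l$ cyclically, we find
\begin{equation}\label{e:J}
J_{ij}J_{kl}=J_{ik}J_{lj}=J_{il}J_{jk}.
\end{equation}
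Suppose that $J_{kl}=0$ for some $k\ne l$. Then the columns $k$ and $l$ are orthonormal vectors supported outside $\{k,l\}$. So $J_{il}J_{jk}\ne0$ for some distinct $i,j\notin\{k,l\}$, contradicting \eqref{e:J}.

Thus all off-diagonal entries are nonzero. After changing the signs of frame vectors, we may assume $J_{1j}>0$ for $j>1$. Taking $i=1$ and $j=2$ in \eqref{e:J} shows that $J_{2k}$ and $J_{2l}$ have opposite signs for all distinct $k,l\ge3$. This is impossible for the three numbers $J_{23},J_{24},J_{25}$. Hence no such frame exists when $m\ge3$. \qed

\end{document}
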